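\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,times}
\usepackage[margin=1in]{geometry}
\def\x{{\bf x}}
\def\y{{\bf y}}
\def\z{{\bf z}}
\def\w{{\bf w}}
\def\e{{\bf e}}
\def\g{{\bf g}}
\def\a{{\bf a}}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}

\begin{document}
\title{The optimal strong threshold for stable polynomial-time\\ compressed sensing}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\centerline{\bf Abstract}\vspace*{0.1in}

The strong thresholds of \cite{Donoho,Stojnic} describe when $\ell_1$-optimization recovers every $k$-sparse vector of length $n$ from $m$ linear measurements. They are far from the limit $m=2k$, since $\ell_1$-optimization needs $m$ of order $k\log(n/k)$. Reed--Solomon decoding reaches $m=2k$, but it can amplify noise exponentially in $k$. We show that a nearly minimal number of measurements, polynomial running time and stability can be had together. For every fixed $\epsilon>0$ and all $k\le n$ we construct a matrix with at most $(2+\epsilon)k$ rows and a polynomial-time decoder that recovers every $k$-sparse vector under arbitrary noise. The noise is amplified by at most $\exp(O(\log^5(2n/k)))$. Thus only polylogarithmically many bits of precision are lost at any sparsity, and a bounded number in the linear regime. In particular, the optimal strong threshold for stable polynomial-time recovery is $k/m=1/2$.

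\vspace*{0.15in}\noindent{\bf Index Terms: Compressed sensing; strong threshold; stability; list decoding}.

\section{Introduction}

A basic problem of compressed sensing is to estimate $\x\in\mathbb R^n$ from
\begin{equation}
\y=A\x+\e, \label{eq:system}
\end{equation}
where $A$ is an $m\times n$ matrix, $\e$ is noise, and $\x$ is $k$-sparse, i.e.\ has at most $k$ nonzero entries. We consider the case where $A$ may be designed, and we ask that one matrix work for all $\x$ and all $\e$. Norms without a subscript are Euclidean norms or the corresponding operator norms.

A \emph{$(k,C)$-scheme} is a rational matrix $A$ with $\|A\|\le1$ together with a decoder. The decoder receives a rational vector $\y$ and a rational $\nu>0$, and runs in time polynomial in $n$ and the bit length of its input. Its output $\hat\x$ must satisfy
\[
\|\hat\x-\x\|\le C\nu\quad\mbox{for every $k$-sparse $\x$ with }\|\y-A\x\|\le\nu .
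\]
So $\log_2C$ is the number of bits of precision lost. Taking $\y$ arbitrarily close to the midpoint of the images of two $k$-sparse vectors shows that
\begin{equation}
\|\w\|\le C\|A\w\|\quad\mbox{for every $2k$-sparse }\w. \label{eq:lower}
\end{equation}
In particular $m\ge\min(2k,n)$.

Two groups of methods are contrasted in the introduction of Stojnic's paper \cite{Stojnic}.
\begin{enumerate}
\item \underline{\emph{Algebraic decoding.}} Prony's method, or Reed--Solomon decoding, recovers $\x$ from $2k$ noiseless measurements \cite{AT,PH}. The Vandermonde matrices it uses have submatrices whose condition number is exponential in $k$ \cite{Moitra,Barnett}. The precision it requires is studied in \cite{ACS}.
\item \underline{\emph{$\ell_1$-optimization and expander methods.}} These are stable \cite{CRT,BGIKS}, but they use a number of measurements of order $k\log(n/k)$. For $\ell_1$-optimization no choice of $A$ avoids this \cite[Chapter 10]{FR}.
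\end{enumerate}
In the linear regime $k=\beta n$, $m=\alpha n$, the largest $\beta$ for which a method recovers all $k$-sparse vectors is its \emph{strong threshold}. For the first group it is $\alpha/2$. For $\ell_1$-optimization with a Gaussian matrix it is of order $\alpha/\log(1/\alpha)$ for small $\alpha$, and it tends to about $0.24$ as $\alpha\to1$ \cite{Donoho,Stojnic}.

The closest earlier work concerns a weaker guarantee. For signals with a known distribution, Wu and Verd\'u \cite{WV} found the least measurement rate that allows stable recovery. Donoho, Javanmard and Montanari \cite{DJM} reached that rate efficiently by spatial coupling. There the signal and the noise are chosen independently of $A$. For uniform recovery, a Gaussian matrix with $(2+\epsilon)k$ rows is stable, but no polynomial decoder is known for it. We know of no published polynomial-time scheme that is stable near $m=2k$.

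Our main result, Theorem \ref{thm:main}, gives for every fixed $\epsilon>0$ and all $1\le k\le n$ a $(k,C)$-scheme with
\[
m\le(2+\epsilon)k,\qquad \log C=O\big(\log^5(2n/k)\big).
\]
For $k=\sqrt n$, for example, it loses $O(\log^5n)$ bits, while Prony's method loses at least of order $\sqrt n$. With this few measurements every scheme must lose of order $\log(n/k)$ bits (Lemma \ref{lm:converse}).

The matrix is a product $A=G\Psi$. The tall matrix $\Psi$ samples rational functions $\sum_i x_i/(\zeta-i)$ at points arranged along binary trees, with weights that decrease steeply down each tree. Suppose that $\Psi\x$ is known to some accuracy. A convex program then predicts each sample much more accurately, unless a certain polynomial has zeros near the preceding samples. Counting zeros confines the exceptions to about $2k$ samples, and these come in long blocks. Long blocks are cheap to locate, so $G$ can correct them with about $2k$ rows. This improves the accuracy, and the process is repeated.

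Section \ref{sec:key} states the known results that we use. Section \ref{sec:red} reduces sparse recovery to block-sparse recovery and obtains a scheme with $O(k)$ rows. Section \ref{sec:list} uses that scheme as a component to reach $(2+\epsilon)k$ rows. Section \ref{sec:disc} discusses what remains open.

\section{Key theorems}\label{sec:key}

Divide the coordinates of $\mathbb R^{MD}$ into $M$ blocks of length $D$. A vector is \emph{$K$-block-sparse} if it vanishes outside $K$ blocks. A \emph{$(K,C)$-block scheme} is a rational matrix $G$ with $\|G\|\le1$ and a polynomial-time decoder such that
\begin{itemize}
\item[(B1)] $\|\w\|\le C\|G\w\|$ for every $K$-block-sparse $\w$;
\item[(B2)] given $\y$ and $\nu>0$, the decoder returns a list of vectors, and every $K$-block-sparse $\w$ with $\|\y-G\w\|\le\nu$ is within $C\nu$ of a member of the list.
\end{itemize}
Since a list is allowed, $G$ may have only slightly more than $KD$ rows. We always take $C$ to be a positive integer known to the decoder.

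The first theorem is the standard guarantee for block-sparse recovery \cite{BCDH,EM}; see also \cite{SPH}.

\begin{theorem}(\cite{BCDH,EM} Block-sparse recovery)\label{thm:block}
There is an absolute integer $c_0$ with the following property. Let $K\le M$ and $D\ge\log(eM/K)$. With probability at least $0.99$, a $c_0KD\times MD$ matrix of independent random signs, suitably scaled, gives a $(K,O(\sqrt{M/K}))$-block scheme with lists of size one.
\end{theorem}

\textbf{Remark:} In the references the columns have unit length and the error is $O(\nu)$. The matrix then has norm $O(\sqrt{M/K})$, which accounts for the factor above.

The \emph{cut norm} of a matrix is the largest absolute value of the sum of its entries over a rectangle, i.e.\ over a set of rows times a set of columns.

\begin{theorem}(\cite{AN} Approximating the cut norm)\label{thm:cut}
There are an absolute constant $0<c_1\le 1$ and a deterministic polynomial algorithm that, given a rational matrix, finds a rectangle whose sum has absolute value at least $c_1$ times the cut norm.
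\end{theorem}

We also use the ellipsoid method \cite{GLS} in the following form. Suppose that a convex set has a polynomial-time separation algorithm and contains a ball of radius $2^{-L}$ within distance $2^L$ of the origin. Then a rational point of the set can be found in time polynomial in $L$ and the dimension. If there is no such ball, the method either returns a point of the set or reports failure, within the same time.

\section{Reduction to block-sparse recovery}\label{sec:red}

\subsection{Parameters and the matrix $\Psi$}

Fix integers $J\ge10$ and $D_0\ge2$. Constants in $O(\cdot)$ may depend on them. Let $h$ be the least positive integer with $2^h-1\ge JD_0hn/k$, and put
\[
b=2^h-1,\qquad D=D_0h .
\]
Then $h=O(\log(2n/k))$ and $JD\le b$. We first dispose of very small $k$, for which Prony's method is stable enough.

\begin{lemma}\label{lm:prony}
If $k<JD$, there is a $(k,C)$-scheme with at most $2k$ rows and $\log C=O(h^2)$.
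\end{lemma}
\begin{proof}
If $n\le2k$ use the identity. Otherwise measure $y_r=\sum_ix_ii^r$ for $0\le r<2k$. Normalizing this matrix costs a factor $n^{O(k)}$, so suppose that each $y_r$ has error at most $\nu$. By Lagrange interpolation, a square Vandermonde matrix on at most $k+1$ of the nodes $1,\dots,n$ has an inverse of norm $n^{O(k)}$.

Using $k+1$ linear programs, find $g(\zeta)=\sum_{j\le k}g_j\zeta^j$ with $\max_j|g_j|=1$ that minimizes $\max_{r<k}|\sum_jg_jy_{r+j}|$. A polynomial vanishing on the support of $\x$ shows that the minimum is at most $(k+1)\nu$. Hence $|\sum_ix_ig(i)i^r|\le2(k+1)\nu$ for $r<k$, and so $|x_ig(i)|\le n^{O(k)}\nu$ for all $i$.

Let $Z$ be the $k$ nodes where $|g|$ is smallest. Among any $k+1$ nodes one has $|g(i)|\ge n^{-O(k)}$, so this bound holds at every node outside $Z$. There $|x_i|\le n^{O(k)}\nu$. Solving the first $k$ equations on $Z$ gives $\x$ within $n^{O(k)}\nu$. Finally, $k=O(h)$ and $\log n=\log k+\log(n/k)=O(h)$.
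\end{proof}

From now on $k\ge JD$, which gives $b=O(n)$. Pad $\x$ with zeros and divide it into $N=\lceil n/b\rceil$ \emph{buckets} of length $b$. Put
\begin{equation}
M=NbJ,\qquad K=\lfloor(2+10/J)k/D\rfloor. \label{eq:MK}
\end{equation}
We have $N\le2k/(JD)$ and $K\ge2k/D$, so $1\le M/K\le b$.

The matrix $\Psi$ acts on each bucket separately. Number the coordinates of a bucket $1,\dots,b$ and let
\[
F(\zeta)=\frac1{6b^2}\sum_{i=1}^b\frac{x_i}{\zeta-i}.
\]
Regard $1,\dots,b$ also as the nodes of a binary tree. The root is $2^{h-1}$ and has depth $0$. An odd multiple $u$ of $2^l$, $l\ge1$, has children $u\pm2^{l-1}$. Put
\[
o_u=u+\frac1{4b},\qquad \eta=\frac1{32b^2},\qquad \gamma=\frac{\eta}{6JD}.
\]
The \emph{sample points} of node $u$ are $o_u+3i\gamma$ for $1\le i\le JD$. They lie within $\eta/2$ of $o_u$. Divide them into blocks $(u,1),\dots,(u,J)$ of $D$ points each. A point $\zeta$ of block $(u,j)$ has \emph{rank}
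\[
\omega(\zeta)=J\cdot\mbox{depth}(u)+j-1<hJ .
\]
For a rational $0<\xi<1$, to be chosen in (\ref{eq:xi}), define
\[
(\Psi\x)_\zeta=\xi^{\omega(\zeta)}F(\zeta).
\]
Over all buckets, $\Psi\x$ has $M$ blocks of length $D$.

A sample point of $u$ is at distance between $1/(4b)$ and $1/(3b)$ from $u$, and at least $1/2$ from every other integer. So $|F(\zeta)|\le\max_i|x_i|/b$ at each of the at most $b^2$ sample points of a bucket. At a node $u$ with the largest $|x_u|$ we have $6b^2|F(\zeta)|\ge(3b-2b)|x_u|$. Therefore, for all $\x$,
\begin{equation}
\frac{\xi^{hJ}}{6b^2}\|\x\|\le\|\Psi\x\|\le\|\x\|. \label{eq:Psi}
\end{equation}

\subsection{Predicting the samples}

Write $\z=\Psi\x$. Given an approximation $\z'$ of $\z$, we will compute a vector $\hat\z$ that is much closer to $\z$ outside $K$ blocks.

\subsubsection{One bucket}

Here all vectors are restricted to one bucket. Let $t>0$ and $f_\zeta=\xi^{-\omega(\zeta)}z'_\zeta$. A \emph{certificate of degree $d$} for $(\z',t)$ is a triple of real polynomials $P_0,P_1,P_2$ of degree at most $2d$ such that
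\begin{itemize}
\item[(C1)] $\sum_{i\ge1}|P_0^{(i)}(o_u)|\,\eta^i/i!<P_0(o_u)$ for every node $u$;
\item[(C2)] $\begin{pmatrix}P_0&P_1\\P_1&P_2\end{pmatrix}$ is positive definite at $\zeta$ and at $\zeta\pm\gamma$, for every sample point $\zeta$;
\item[(C3)] $P_0(\zeta)f_\zeta^2-2P_1(\zeta)f_\zeta+P_2(\zeta)<4t^2\xi^{-2\omega(\zeta)}P_0(\zeta)$ for every sample point $\zeta$.
\end{itemize}
This is a convex relaxation of the square of the Welch--Berlekamp equation $qf=p$ \cite{WB}. Relaxing a squared denominator to a positive polynomial is also a known device in model reduction \cite{SMD}. The \emph{prediction} of the certificate is
\[
\hat z_\zeta=\xi^{\omega(\zeta)}P_1(\zeta)/P_0(\zeta).
\]
For every $f$ we have
\begin{equation}
\frac{P_0f^2-2P_1f+P_2}{P_0}=\Big(f-\frac{P_1}{P_0}\Big)^2+\frac{P_0P_2-P_1^2}{P_0^2}. \label{eq:square}
\end{equation}
Hence (C2) and (C3) give $\|\hat\z-\z'\|_\infty\le2t$.

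\begin{lemma}\label{lm:find}
There is a polynomial algorithm that, given rational $\z'$ and $t$, returns a certificate or fails. If $\|\z'-\Psi\x\|_\infty\le t$ for some $\x$ with $s$ nonzero entries, it returns a certificate of degree at most $s$.
\end{lemma}
\begin{proof}
For each $d$ the certificates form a convex set, and a violated condition gives a separating hyperplane. We run the ellipsoid method for $d=0,1,\dots,b$ and return the first certificate found. It remains to exhibit a ball of certificates when $d=s$.

Write $F=p/q$, where $q$ is the monic polynomial whose roots form the support of $\x$. Take
\[
(P_0,P_1,P_2)=\big(q^2,\;pq,\;p^2+t^2(4b)^{-2b}\big).
\]
All points occurring in (C1)--(C3) are at distance at least $1/(4b)$ from the integers, so $|q|\ge(4b)^{-b}$ there. The left side of (C1) is at most $((1+4b\eta)^{2s}-1)P_0(o_u)\le(e^{1/4}-1)P_0(o_u)$. The determinant in (C2) is $q^2t^2(4b)^{-2b}$. The left side of (C3) is $q^2(f_\zeta-F)^2+t^2(4b)^{-2b}$, which is at most half of the right side.

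By (\ref{eq:Psi}), the coefficients of the $P_i$ are at most $2^{L}$, with $L$ polynomial in $n$ and the input length. All the inequalities hold with a margin $2^{-L}$ of the same kind. They therefore persist on a ball of the required size.
\end{proof}

The next lemma is the main step of the paper.

\begin{lemma}\label{lm:zeros}
There is $\Lambda=O(h^3)$, independent of $\xi$, with the following property. Let $\z=\Psi\x$, where $\x$ has $s$ nonzero entries. Let $\hat\z$ be the prediction of any certificate of degree $d$ for $(\z',t)$, and let $t_1\ge\max(t,\|\z'-\z\|_\infty)$. Then, outside at most $(1+3/J)(s+d)/D+1$ blocks,
\begin{equation}
|\hat z_\zeta-z_\zeta|\le3e^{\Lambda/2}\xi\,t_1. \label{eq:gain}
\end{equation}
\end{lemma}
\begin{proof}
With $F=p/q$ as above, consider the rational function
\[
R=\frac{P_0F^2-2P_1F+P_2}{P_0}=\frac{Q}{q^2P_0},\qquad Q=P_0p^2-2P_1pq+P_2q^2.
\]
Both $Q$ and $q^2P_0$ have degree at most $2(s+d)$. By (\ref{eq:square}), (C2), (C3) and the triangle inequality in the plane, every sample point satisfies
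\begin{equation}
|\hat z_\zeta-z_\zeta|\le\xi^{\omega(\zeta)}\sqrt{R(\zeta)}\le3t_1. \label{eq:R}
\end{equation}

\underline{\emph{Step 1: Counting zeros.}} Call a sample point $\zeta$ \emph{marked} if $Q$ has a complex zero at distance less than $\gamma$ from $\zeta$. By (C2), $Q$ is positive at $\zeta\pm\gamma$, so it has an even number of real zeros between these two points, counted with multiplicity. Its other zeros come in conjugate pairs. The disc around a marked point thus contains at least two zeros. These discs are disjoint, so at most $s+d$ points are marked.

\underline{\emph{Step 2: Bounding the oscillation of $R$.}} Write $R(\zeta)=a\prod_\varrho(\zeta-\varrho)^{\pm1}$, where $\varrho$ runs over the at most $4(s+d)$ zeros of $Q$ and of $q^2P_0$, without cancellation. With the same signs define
\[
\varphi(\zeta)=\log|a|+\sum_\varrho\pm\log\max(|\zeta-\varrho|,\gamma).
\]
By (C1), $P_0$ has no zero within $\eta$ of any $o_u$, and neither has $q$. So the zeros of the denominator are at distance at least $\eta/2\ge\gamma$ from the sample points. It follows that $\log R\le\varphi$ at every sample point, with equality at the unmarked ones.

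On the real interval $[0,b+1]$ each term of $\varphi$ is monotone on either side of $\mbox{Re}\,\varrho$. Its total variation is at most $2\log(1+(b+1)/\gamma)$. Since $\gamma\ge1/(192b^3)$, the total variation of $\varphi$ is at most $c(s+d)h$ for an absolute constant $c$.

Let $I_u$ be the smallest interval containing the sample points of $u$ and of its parent, if it has one. A real number lies in at most two intervals $I_u$ of a given depth. Hence the oscillations of $\varphi$ on the intervals $I_u$ add up to at most $2c(s+d)h^2$. Put $\Lambda=2cJ^2Dh^2$, and call $u$ \emph{regular} if the oscillation on $I_u$ is at most $\Lambda$. At most $(s+d)/(J^2D)$ nodes are irregular. They carry at most $(s+d)/(JD)$ blocks.

\underline{\emph{Step 3: Comparing consecutive blocks.}} Let $u$ be regular and let $\zeta$ lie in block $(u,j)$. Suppose that there is an unmarked point $\zeta'$ in block $(u,j-1)$ or, when $j=1$, among the sample points of the parent of $u$. Then $R(\zeta)\le e^\Lambda R(\zeta')$ and $\omega(\zeta')\le\omega(\zeta)-1$. Using the first inequality of (\ref{eq:R}) at $\zeta$ and the second at $\zeta'$ gives (\ref{eq:gain}).

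We count the blocks for which no such $\zeta'$ exists. At most $(s+d)/D$ blocks are completely marked, which bounds the number of exceptions with $j\ge2$. At most $(s+d)/(JD)$ nodes are completely marked, and each has at most two children. So there are at most $2(s+d)/(JD)$ exceptions with $j=1$, besides the first block of the root. Adding the blocks of irregular nodes gives the stated count.
\end{proof}

\subsubsection{All buckets}

Put $N_0=\lfloor k/(J^2Db)\rfloor$ and $a_0=\lfloor\sqrt{N_0+1}\rfloor$. We use three simple facts.
\begin{itemize}
\item Any $N_0$ buckets contain at most $k/(JD)$ blocks.
\item A vector of norm at most $\rho$ has entries larger than $\rho/a_0$ in magnitude in at most $N_0$ buckets.
\item A vector with all entries at most $\rho/a_0$ in magnitude has norm at most $3b^2\rho$. Indeed, $MD\le2kb\le2J^2Db^2(N_0+1)\le8b^4a_0^2$.
\end{itemize}
The procedure $\textsc{Predict}(\z',\rho)$ applies Lemma \ref{lm:find} with $t=\rho/a_0$ in every bucket, counting a failure as infinite degree. It discards $N_0$ buckets of largest degree. It \emph{accepts} if the remaining degrees add up to at most $k$. In that case it returns the vector $\hat\z$ equal to $\z'$ on the discarded buckets and to the predictions elsewhere. Let $B=\lceil9b^2e^{\Lambda/2}\rceil$.

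\begin{lemma}\label{lm:predict}
Let $\z=\Psi\x$ with $\x$ $k$-sparse.
\begin{itemize}
\item[(a)] If $\|\z'-\z\|\le\rho$, then $\textsc{Predict}(\z',\rho)$ accepts.
\item[(b)] Whenever it accepts, $\|\hat\z-\z'\|\le6b^2\rho$ and $\hat\z-\z=\w+\g$, where $\w$ is $K$-block-sparse and $\|\g\|\le\xi B\max(\rho,\|\z'-\z\|)$.
\end{itemize}
\end{lemma}
\begin{proof}
In (a), all but $N_0$ buckets satisfy the hypothesis of Lemma \ref{lm:find}. Their degrees add up to at most $k$.

The first claim of (b) follows from $\|\hat\z-\z'\|_\infty\le2\rho/a_0$. For the second, let $t_1=\max(\rho,\|\z'-\z\|)/a_0$. Set aside the discarded buckets and the at most $N_0$ buckets where $\|\z'-\z\|_\infty>t_1$. Apply Lemma \ref{lm:zeros} to the rest, on which the numbers $s+d$ add up to at most $2k$. The number of blocks set aside or excepted is at most
\[
\frac{2k}{JD}+\Big(1+\frac3J\Big)\frac{2k}D+N\le\Big(2+\frac{10}J\Big)\frac kD,
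\]
hence at most $K$. On the other blocks (\ref{eq:gain}) holds, which bounds $\g$.
\end{proof}

\subsection{The decoder}

Let $G$ be the matrix of a $(K,C)$-block scheme on $M$ blocks of length $D$. Put
\begin{equation}
C_1=36Cb^2,\qquad \xi=\frac1{16BCC_1},\qquad A=G\Psi. \label{eq:xi}
\end{equation}
This choice is not circular, since $B$ and $G$ do not depend on $\xi$. Let $\x$ be $k$-sparse, $\z=\Psi\x$ and $\|\y-G\z\|\le\nu$.

We need a way to recognize a good member of a list. Call $\z'$ \emph{$\rho$-admissible} if $\textsc{Predict}(\z',\rho)$ accepts and $\|G\z'-\y\|\le2\rho$. The decoder can test this.

\begin{lemma}\label{lm:adm}
Let $\rho\ge\nu$. If $\|\z'-\z\|\le\rho$, then $\z'$ is $\rho$-admissible. If $\z'$ is $\rho$-admissible, then $\|\z'-\z\|\le C_1\rho$.
\end{lemma}
\begin{proof}
The first claim follows from Lemma \ref{lm:predict}(a) and $\|G\|\le1$. For the second, we may assume that $\rho_1=\|\z'-\z\|\ge\rho$. By Lemma \ref{lm:predict}(b), $\z'-\z$ is within $6b^2\rho+\xi B\rho_1$ of a $K$-block-sparse vector. Also $\|G(\z'-\z)\|\le3\rho$. So (B1) gives
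\[
\rho_1\le3C\rho+(C+1)(6b^2\rho+\xi B\rho_1)\le18Cb^2\rho+\rho_1/2. \qedhere
\]
\end{proof}

The decoder maintains a number $\rho\ge\nu$ and a $\rho$-admissible vector $\z'$. It starts from $\z'=0$ and $\rho=\|\y\|_1+\nu$. This vector is admissible, by Lemma \ref{lm:predict}(a) applied to the zero signal. While $\rho\ge16C\nu$ it repeats two steps.

\underline{\emph{Step 1:}} Compute $\hat\z=\textsc{Predict}(\z',C_1\rho)$. By Lemmas \ref{lm:predict} and \ref{lm:adm} the procedure accepts, and $\hat\z-\z=\w+\g$ with $\w$ $K$-block-sparse and $\|\g\|\le\rho/(16C)$. Thus $\y-G\hat\z$ is within $\rho/(8C)$ of $G(-\w)$.

\underline{\emph{Step 2:}} Run the block decoder on $\y-G\hat\z$ with noise bound $\rho/(8C)$. Add $\hat\z$ to every member of the list and round all entries to multiples of $\rho/(4MD)$. One of the resulting vectors is within $\rho/8+\rho/16+\rho/4<\rho/2$ of $\z$, so it is $(\rho/2)$-admissible. Replace $\z'$ by any $(\rho/2)$-admissible vector among them, and halve $\rho$.

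The number of rounds is polynomial in the input length. By Lemma \ref{lm:adm} and the rounding, so is the bit length of $\z'$. At the end $\|\z'-\z\|\le16CC_1\nu$. The decoder returns the least-squares solution of $\Psi\hat\x=\z'$, without the padding. By (\ref{eq:Psi}),
\[
\|\hat\x-\x\|\le96b^2\xi^{-hJ}CC_1\nu .
\]
If no $k$-sparse vector fits the input, the decoder is simply stopped at its time bound. Since $\log(1/\xi)=O(h^3+\log C)$, we have proved the following.

\begin{theorem}(Reduction)\label{thm:red}
Let $k\ge JD$ and let $M,K$ be as in (\ref{eq:MK}). A $(K,C)$-block scheme on $M$ blocks of length $D$ gives a $(k,C')$-scheme on $\mathbb R^n$ with the same number of rows and $\log C'=O(h^4+h\log C)$.
\end{theorem}

\begin{corollary}\label{cor:Ok}
There is an absolute integer $c_2$ such that, for all $1\le k\le n$, a random polynomial-time construction gives with probability at least $0.99$ a $(k,C)$-scheme with at most $c_2k$ rows and $\log C=O(\log^4(2n/k))$.
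\end{corollary}
\begin{proof}
Take $J=10$ and $D_0=2$. If $k<JD$ use Lemma \ref{lm:prony}. Otherwise $KD\le3k$ and $D=2h\ge\log(eb)\ge\log(eM/K)$. Combine Theorems \ref{thm:block} and \ref{thm:red}.
\end{proof}

\section{Block-sparse recovery from nearly $KD$ measurements}\label{sec:list}

We now replace Theorem \ref{thm:block} by a block scheme with $(1+6/J)KD$ rows. The coordinates of each block are scattered among many small checks, as in the codes of Alon, Edmonds and Luby \cite{AEL}. Each check is list decoded by exhaustive search, and a regularity lemma makes the choices consistent. This way of list decoding is due, over finite alphabets, to Srivastava and Tulsiani \cite{ST} and Jeronimo and Singh \cite{JS}. We need a version for noisy real data in which $K/M$ may tend to zero.

Fix $J\ge10$ and put
\[
\ell=J^{2J},\qquad \theta=\frac1{48c_2\ell^2J^2}.
\]
We will choose a small $\delta\le\theta$, then a large integer $\mu$, and then a large integer $D_1$, all depending only on $J$. Assume $K\le M$ and $D\ge D_1\log(eM/K)$, and put
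\[
\lambda=J\mu,\qquad r=\lambda+3\mu,\qquad k_1=KD,\qquad V=\lceil k_1/\lambda\rceil,\qquad n_1=\lceil MD/(\delta V)\rceil .
\]
For $D_1\ge J\lambda$ we have $k_1\le\lambda V\le(1+1/J)k_1$ and $r\le n_1=O(M/K)$.

\subsection{The local matrix}

Generic linear codes are known to have short lists \cite{BGM}. We give a direct proof of the stable version that we need, using the pruning argument of \cite{KRSW}. It matters that $\ell$ does not depend on $\mu$.

\begin{lemma}\label{lm:local}
Let $\Phi$ be an $r\times n_1$ matrix with independent entries, uniform on the integers from $1$ to a sufficiently large $n_1^{O(1)}$. There is an integer $\kappa=n_1^{O(1)}$ such that with probability at least $0.99$:
\begin{itemize}
\item[(a)] $\|\Phi\|\le\kappa$, and $\|\a\|\le\kappa\|\Phi\a\|$ for all $r$-sparse $\a$;
\item[(b)] for all $\y$ and $t$, among any $\ell+1$ vectors $\a$ that are $(\lambda+\mu)$-sparse and satisfy $\|\Phi\a-\y\|\le t$, two are within $\kappa t$ of each other.
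\end{itemize}
\end{lemma}
\begin{proof}
First let the entries of $\Phi$ be algebraically independent real numbers. Let $S$ be the set of $(\lambda+\mu)$-sparse solutions of $\Phi\a=\y$. Suppose that $S$ has $J+1$ affinely independent members. Over the field generated by their entries, each row of $\Phi$ satisfies $J$ independent linear equations. Comparing transcendence degrees gives $rJ\le(J+1)(\lambda+\mu)$, i.e.\ $(J+3)J\le(J+1)^2$, which is false. So the affine hull of $S$ is spanned by at most $J$ members. It is supported on a set $\Omega$ of at most $2J\lambda$ coordinates.

Start from this hull. While the current space has positive dimension, intersect it with $\{a_i=0\}$ for a uniformly random $i\in\Omega$. Fix $\a\in S$ in the current space. A nonzero direction of the space lies in $\ker\Phi$, so it has more than $r$ nonzero entries. At least $2\mu$ of them are at zeros of $\a$. Hence, with probability at least $2\mu/(2J\lambda)=J^{-2}$, the next step keeps $\a$ and lowers the dimension. The process therefore ends at $\{\a\}$ with probability at least $J^{-2J}$. This shows that $|S|\le\ell$.

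For a tuple $\sigma$ of $\ell+1$ supports of size $\lambda+\mu$, let $L_\sigma$ be the matrix of the system $\Phi\a^0=\Phi\a^j$, $1\le j\le\ell$, in unknowns with these supports. Its kernel lies in the union of the subspaces $\{\a^i=\a^j\}$, $i\ne j$, and hence in one of them. So appending the equations $\a^i=\a^j$ for that pair does not raise the rank. Ranks cannot increase under specialization. The same inclusion therefore holds for every $\Phi$ at which $L_\sigma$ has its generic rank.

There are $n_1^{O(1)}$ tuples $\sigma$. By the Schwartz--Zippel lemma, with probability at least $0.99$ the random integer matrix gives every $L_\sigma$ its generic rank and has no zero $r\times r$ minor. The squares of the nonzero singular values of an integer matrix have a product that is a positive integer. Our matrices $L_\sigma$ and $r\times r$ submatrices have bounded size and entries $n_1^{O(1)}$, so their nonzero singular values are at least $n_1^{-O(1)}$. This gives (a). It also shows that a tuple as in (b) is within $n_1^{O(1)}t$ of the corresponding $\ker L_\sigma$, which gives (b).
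\end{proof}

\subsection{The graph}

Assign each of the $MD$ coordinates independently and uniformly to one of $V$ \emph{checks}. We view a coordinate as an edge joining its block to its check. Let $e(T,W)$ count the edges between a set $T$ of blocks and a set $W$ of checks. We require that
\begin{equation}
\Big|e(T,W)-\frac{D|T||W|}V\Big|\le\delta k_1\quad\mbox{for all $W$ and all $T$ with }|T|\le K/\delta. \label{eq:mix}
\end{equation}
By Hoeffding's inequality a given pair fails with probability at most $2e^{-2\delta^3k_1}$. There are at most $2^V(eM/K)^{K/\delta}$ pairs. This number is at most $e^{\delta^3k_1}$ if $\lambda\ge4\delta^{-3}$ and $D_1\ge2\delta^{-4}$. Since $k_1\ge D_1$, (\ref{eq:mix}) holds with probability at least $0.99$ for large $D_1$.

For a set $H$ of edges, let $e_H(T,v)$ count the edges of $H$ between $T$ and the check $v$. The next lemma is a sparse form of weak regularity \cite{FK}, proved by the boosting method of \cite{TTV}.

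\begin{lemma}\label{lm:reg}
There are $\delta\le\theta$ and $\tau$, depending only on $\theta$, such that the following holds under (\ref{eq:mix}). Given a set $U$ of at most $K/\theta$ blocks and a set $H$ of edges, one can in polynomial time partition $U$ into at most $2^\tau$ parts so that
\[
\sum_v|e_H(T,v)-e_H(T',v)|\le\theta k_1
\]
whenever $T,T'\subseteq U$ have equally many elements in each part.
\end{lemma}
\begin{proof}
Identify $H$ with its matrix of edge multiplicities on $U\times\{1,\dots,V\}$. Let $\Gamma\ge H$ be the corresponding matrix of all edges. Put $\pi=D/V$, so that $\pi|U|V\le k_1/\theta$. Take a positive rational $\sigma\le c_1\theta^2/4$ and $\tau=\lceil2/\sigma^2\rceil$. Inner products and norms of matrices in this proof are entrywise.

Start from $X_0=0$ and apply Theorem \ref{thm:cut} to $H-\pi X_i$. Let $f_i$ be plus or minus the indicator of the rectangle found, with $\langle H-\pi X_i,f_i\rangle\ge0$. Stop if this number is less than $\sigma k_1/\theta$. Otherwise let $X_{i+1}$ be $X_i+\sigma f_i$ with its entries truncated to $[0,1]$.

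Suppose that $\tau$ updates are made, and let $\bar f$ be the average of the $f_i$. For any $X$ with entries in $[0,1]$,
\[
\|X_{i+1}-X\|^2\le\|X_i-X\|^2-2\sigma\langle X-X_i,f_i\rangle+\sigma^2|U|V .
\]
Summing shows that the average of $\langle X-X_i,f_i\rangle$ is at most $3\sigma|U|V/4$. Hence $\langle H-\pi X,\bar f\rangle\ge\sigma k_1/(4\theta)$. Now let $X$ be the indicator of $\{\bar f>0\}$. Then
\[
\langle H-\pi X,\bar f\rangle\le\langle\Gamma-\pi{\bf 1},\max(\bar f,0)\rangle\le4^\tau\delta k_1,
\]
by (\ref{eq:mix}), because $\bar f$ is constant on each member of a partition into at most $4^\tau$ rectangles. This is a contradiction if $\delta<4^{-\tau}\sigma/4$.

So the process stops at some $i<\tau$, and then $H-\pi X_i$ has cut norm at most $\theta k_1/4$. Partition $U$ by membership in the row sets of $f_0,\dots,f_{i-1}$. Rows of $X_i$ in the same part are equal, so the sums of the rows of $X_i$ over $T$ and over $T'$ agree. The sum of any set of rows of $H-\pi X_i$ has $\ell_1$-norm at most twice the cut norm. The lemma follows.
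\end{proof}

\subsection{The block scheme}

Write $\w_v$ for the restriction of $\w$ to the edges of check $v$. Call a check \emph{large} if it has more than $n_1$ edges. At most $\delta V$ checks are large. Let $G_1\w$ consist of the vectors $\Phi\w_v$ for all other checks, with $\w_v$ padded by zeros.

Let $k_2=\lfloor k_1/(c_2J)\rfloor$. For large $D_1$ we have $k_2\ge k_1/(2c_2J)$. By Corollary \ref{cor:Ok} there is a $(k_2,C_2)$-scheme $G_2$ on $\mathbb R^{MD}$ with $\log C_2=O(\log^4(2M/K))$. Put
\[
G=\frac12\begin{pmatrix}G_1/\kappa\\G_2\end{pmatrix}.
\]
Then $\|G\|\le1$, and the number of rows is at most
\[
rV+c_2k_2\le(1+3/J)(1+1/J)k_1+k_1/J\le(1+6/J)k_1.
\]

Let $\w$ be supported on a set $T$ of exactly $K$ blocks. Call a check \emph{overloaded} if more than $\lambda+\mu$ of its edges come from $T$. If $W$ is the set of overloaded checks, (\ref{eq:mix}) gives $(\lambda+\mu)|W|\le\lambda|W|+\delta k_1$. So $|W|\le J\delta V$.

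Put $\chi=6\ell^2J\theta$, so that $4\chi k_1\le k_2$. By (\ref{eq:mix}),
\begin{equation}
\mbox{any set of at most $\chi V$ checks receives at most $2\chi k_1$ edges from $T$}. \label{eq:few}
\end{equation}

To prove (B1), write $\w=\w'+\w''$, where $\w''$ is the part on large or overloaded checks. By Lemma \ref{lm:local}(a), $\|\w'\|\le\kappa\|G_1\w\|$. By (\ref{eq:few}), $\w''$ is $k_2$-sparse, so (\ref{eq:lower}) gives $\|\w''\|\le C_2(\|G_2\w\|+\|\w'\|)$. Thus (B1) holds with the constant $\kappa^{O(1)}C_2$.

For (B2), suppose that we are given $G\w$ within $\nu$. Then we know $G_1\w$ within $2\kappa\nu$. Let $\y_v$ be the resulting estimate of $\Phi\w_v$. Choose a rational $t$ between $2\kappa\nu/\sqrt{\delta V}$ and twice this number. Call $v$ \emph{noisy} if $\|\y_v-\Phi\w_v\|>t$. At most $\delta V$ checks are noisy. The decoder has three steps.

\underline{\emph{Step 1: Local lists.}} At each check $v$ that is not large, solve $\Phi\a=\y_v$ by least squares on every set of at most $\lambda+\mu$ of its edges. Keep the solutions with residual at most $t$. Among them choose a maximal family with pairwise distances greater than $\kappa t$. By Lemma \ref{lm:local}(b) it has at most $\ell$ members. In each member, replace the entries of magnitude at most $3\kappa t$ by zero. Call the results $\a^{v,1},\a^{v,2},\dots$. All of them satisfy
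\begin{equation}
\|\Phi\a^{v,j}-\y_v\|\le\kappa^{O(1)}t. \label{eq:res}
\end{equation}

Suppose that $v$ is not large, overloaded or noisy. The least-squares solution on the support of $\w_v$ is kept, and it is within $2\kappa t$ of $\w_v$. So some member of the family is within $3\kappa t$ of $\w_v$. Once its small entries are removed, its support lies in that of $\w_v$. Hence at such a check
\begin{equation}
\mbox{some $\a^{v,j}$ is supported on edges from $T$}. \label{eq:true}
\end{equation}

\underline{\emph{Step 2: Candidates for $T$.}} Let $H_j$ be the union over $v$ of the supports of $\a^{v,j}$, and let $H=H_1\cup\dots\cup H_\ell$. Then $|H|\le\ell(\lambda+\mu)V\le2\ell k_1$. Let $U$ be the set of blocks with at least $2\ell\theta D$ edges in $H$, so that $|U|\le K/\theta$.

Apply Lemma \ref{lm:reg} to $U$ and each $H_j$, and take the common refinement of the $\ell$ partitions. It has a bounded number of parts. For every possible sequence of intersection sizes with these parts, choose one set $T'\subseteq U$ having those sizes. This gives polynomially many candidates.

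One candidate $T'$ has the same intersection sizes as $T\cap U$. The blocks of $T\setminus U$ contain at most $2\ell\theta k_1$ edges of $H$. So for this $T'$,
\[
\sum_j\sum_v|e_{H_j}(T,v)-e_{H_j}(T',v)|\le3\ell^2\theta k_1 .
\]
Thus at most $3\ell^2\theta k_1/\mu\le3\ell^2J\theta V$ checks have a term larger than $\mu$ in this sum. Call these checks \emph{bad}, together with the large, overloaded and noisy ones. There are at most $\chi V$ bad checks.

\underline{\emph{Step 3: Selection and correction.}} For every candidate $T'$ form a vector $\tilde\w$ as follows. At each check $v$ choose some $\a^{v,j}$ whose support has at most $\mu$ edges from outside $T'$, and set $\tilde\w_v=\a^{v,j}$. If there is none, set $\tilde\w_v=0$.

Consider the candidate singled out in Step 2 and a check $v$ that is not bad. By (\ref{eq:true}) a choice exists. The support of any choice has at most $2\mu$ edges from outside $T$. So $\tilde\w_v-\w_v$ has at most $\lambda+3\mu=r$ nonzero entries. By (\ref{eq:res}) and Lemma \ref{lm:local}(a), its norm is at most $\kappa^{O(1)}t$.

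On the bad checks $\tilde\w$ has at most $(\lambda+\mu)\chi V\le2\chi k_1$ nonzero entries, and so has $\w$ by (\ref{eq:few}). Therefore $\w-\tilde\w$ is within $\kappa^{O(1)}t\sqrt V=\kappa^{O(1)}\nu$ of a $k_2$-sparse vector. We know $G_2(\w-\tilde\w)$ within $2\nu$. For every candidate, run the decoder of $G_2$ on this estimate with the noise bound $\kappa^{O(1)}\nu$, add $\tilde\w$ to its output, and put the result on the list. The candidate singled out in Step 2 gives a vector within $\kappa^{O(1)}C_2\nu$ of $\w$.

This proves (B2). The only random choices were $\Phi$, the graph and $G_2$, so we obtain the following.

\begin{theorem}(Block scheme)\label{thm:list}
For every $J\ge10$ there is $D_1$ such that, whenever $K\le M$ and $D\ge D_1\log(eM/K)$, the construction above gives with probability at least $0.97$ a $(K,C)$-block scheme with at most $(1+6/J)KD$ rows and $\log C=O(\log^4(2M/K))$.
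\end{theorem}

\subsection{Strong threshold}

We can now state the main result.

\begin{theorem}(Stable recovery from $(2+\epsilon)k$ measurements)\label{thm:main}
Fix $\epsilon>0$. There are a constant $c_\epsilon$, a randomized polynomial-time construction and a deterministic polynomial-time decoder with the following property. Given any $1\le k\le n$, the construction produces a rational $m\times n$ matrix $A$ with $m\le(2+\epsilon)k$, together with the data used by the decoder. With probability at least $0.97$ we have $\|A\|\le1$ and, simultaneously for all $k$-sparse $\x\in\mathbb R^n$ and all rational $\y$ and $\nu>0$ with $\|\y-A\x\|\le\nu$, the output of the decoder satisfies
\[
\|\hat\x-\x\|\le\exp\big(c_\epsilon\log^5(2n/k)\big)\,\nu .
\]
\end{theorem}
\begin{proof}
Take an integer $J\ge\max(10,28/\epsilon)$, the corresponding $D_1$, and $D_0=2D_1$. If $k<JD$ use Lemma \ref{lm:prony}. Otherwise $M/K\le b$ gives $D=2D_1h\ge D_1\log(eM/K)$. Theorem \ref{thm:list} provides a block scheme with $\log C=O(h^4)$ and at most
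\[
(1+6/J)(2+10/J)k\le(2+28/J)k
\]
rows. Theorem \ref{thm:red} turns it into a $(k,C')$-scheme with $\log C'=O(h^5)$.
\end{proof}

\textbf{Remark:} The signal need not be exactly sparse, and the noise level need not be known. Let $\x$ in (\ref{eq:system}) be arbitrary and let $\x_k$ keep its $k$ entries of largest magnitude. Given an integer $p\ge0$, run the decoder with $\nu=2^{-p},2^{1-p},\dots$ until $\nu\ge\|\y\|$. Keep the $k$ entries of largest magnitude in each output. Among these vectors and $0$, return one with the smallest residual. Since $\|\y-A\x_k\|\le\|\x-\x_k\|+\|\e\|$, (\ref{eq:lower}) gives
\[
\|\hat\x-\x\|\le O(C^2)\big(\|\x-\x_k\|+\|\e\|+2^{-p}\big),
\]
where $C$ is the factor in Theorem \ref{thm:main}. The running time is polynomial in $p$ as well.

The following standard bounds hold regardless of running time.

\begin{lemma}\label{lm:converse}
A $(k,C)$-scheme with $m<n$ satisfies $m\ge2k$,
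\[
C^2\ge\frac{2k}{m+1-2k}\qquad\mbox{and}\qquad 1+2C\ge\Big(\frac n{4k}\Big)^{k/(2m)}.
\]
\end{lemma}
\begin{proof}
We saw that $m\ge2k$ follows from (\ref{eq:lower}). Take a nonzero $(m+1)$-sparse vector of $\ker A$. Write it as $\w'+\w''$, where $\w'$ holds its $2k$ entries of largest magnitude. By (\ref{eq:lower}), $\|\w'\|\le C\|\w''\|$, while $\|\w''\|^2\le(m+1-2k)\|\w'\|^2/(2k)$. This gives the first inequality.

There are at least $(n/(4k))^{k/2}$ sets of size $k$ with pairwise intersections smaller than $k/2$ \cite[Chapter 10]{FR}. Their normalized indicator vectors are at distance at least $1$ from each other. Their images are $(1/C)$-separated points in the unit ball of $\mathbb R^m$, and there are at most $(1+2C)^m$ such points.
\end{proof}

\begin{corollary}(Optimal strong threshold)
Let $0<\alpha<1$ and $0<\beta<1$. There are $(\lfloor\beta n\rfloor,C)$-schemes with at most $\alpha n$ rows for all large $n$, with $C$ independent of $n$, if and only if $\beta<\alpha/2$.
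\end{corollary}
\begin{proof}
For $\beta<\alpha/2$ apply Theorem \ref{thm:main} with $\epsilon=\alpha/\beta-2$. For $\beta\ge\alpha/2$ apply Lemma \ref{lm:converse}.
\end{proof}

\section{Discussion}\label{sec:disc}

When the matrix can be designed, the gap between the strong threshold of $\ell_1$-optimization and $\alpha/2$ is not the price of efficiency or of stability. Both can be kept arbitrarily close to $\alpha/2$. The result also has a coding form, obtained by applying $A$ to a received word. The null-space of $A$ is a real code of dimension at least $n-(2+\epsilon)k$. In polynomial time it corrects $k$ errors of arbitrary size, in the presence of small noise on all coordinates.

The result is theoretical. The constant $c_\epsilon$ and the degree of the polynomial running time grow very rapidly as $\epsilon\to0$, mainly because of Lemma \ref{lm:reg}. In Corollary \ref{cor:Ok} all constants are absolute. The matrices are random, and we give no efficient test that a sampled matrix is good. The theorem also says nothing about a matrix that is given to us, such as a Gaussian one.

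The main remaining question is the size of $C$. At $m=(2+\epsilon)k$, Lemma \ref{lm:converse} forces a power of $n/k$, while Theorem \ref{thm:main} gives a quasi-polynomial in $n/k$. We have not optimized the exponent $5$. Our construction pays a power of $n/k$ or more at each of about $\log(n/k)$ ranks, so reaching the exponent $1$ would need a different idea.

\begin{thebibliography}{99}\small
\bibitem{AT} M. Ak\c{c}akaya and V. Tarokh. A frame construction and a universal distortion bound for sparse representations. \emph{IEEE Trans. Signal Process.}, 56, 2008.
\bibitem{AEL} N. Alon, J. Edmonds, and M. Luby. Linear time erasure codes with nearly optimal recovery. \emph{FOCS}, 1995.
\bibitem{AN} N. Alon and A. Naor. Approximating the cut-norm via Grothendieck's inequality. \emph{SIAM J. Comput.}, 35, 2006.
\bibitem{ACS} E. Ardestanizadeh, M. Cheraghchi, and A. Shokrollahi. Bit precision analysis for compressed sensing. arXiv:0901.2147, 2009.
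\bibitem{BCDH} R. Baraniuk, V. Cevher, M. Duarte, and C. Hegde. Model-based compressive sensing. \emph{IEEE Trans. Inform. Theory}, 56, 2010.
\bibitem{Barnett} A. Barnett. How exponentially ill-conditioned are contiguous submatrices of the Fourier matrix? \emph{SIAM Review}, 64, 2022.
\bibitem{BGIKS} R. Berinde, A. Gilbert, P. Indyk, H. Karloff, and M. Strauss. Combining geometry and combinatorics: a unified approach to sparse signal recovery. \emph{Allerton}, 2008.
\bibitem{BGM} J. Brakensiek, S. Gopi, and V. Makam. Generic Reed--Solomon codes achieve list-decoding capacity. \emph{STOC}, 2023.
\bibitem{CRT} E. Cand\`es, J. Romberg, and T. Tao. Stable signal recovery from incomplete and inaccurate measurements. \emph{Comm. Pure Appl. Math.}, 59, 2006.
\bibitem{Donoho} D. Donoho. High-dimensional centrally symmetric polytopes with neighborliness proportional to dimension. \emph{Discrete Comput. Geom.}, 35, 2006.
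\bibitem{DJM} D. Donoho, A. Javanmard, and A. Montanari. Information-theoretically optimal compressed sensing via spatial coupling and approximate message passing. \emph{IEEE Trans. Inform. Theory}, 59, 2013. arXiv:1112.0708.
\bibitem{EM} Y. Eldar and M. Mishali. Robust recovery of signals from a structured union of subspaces. \emph{IEEE Trans. Inform. Theory}, 55, 2009.
\bibitem{FR} S. Foucart and H. Rauhut. \emph{A Mathematical Introduction to Compressive Sensing}. Birkh\"auser, 2013.
\bibitem{FK} A. Frieze and R. Kannan. Quick approximation to matrices and applications. \emph{Combinatorica}, 19, 1999.
\bibitem{GLS} M. Gr\"otschel, L. Lov\'asz, and A. Schrijver. \emph{Geometric Algorithms and Combinatorial Optimization}. Springer, 1988.
\bibitem{JS} F. G. Jeronimo and A. Singh. List decoding expander-based codes via fast approximation of expanding CSPs: I. Preprint, 2025.
\bibitem{KRSW} S. Kopparty, N. Ron-Zewi, S. Saraf, and M. Wootters. Improved decoding of folded Reed--Solomon and multiplicity codes. \emph{FOCS}, 2018.
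\bibitem{Moitra} A. Moitra. Super-resolution, extremal functions and the condition number of Vandermonde matrices. \emph{STOC}, 2015.
\bibitem{PH} F. Parvaresh and B. Hassibi. Explicit measurements with almost optimal thresholds for compressed sensing. \emph{ICASSP}, 2008.
\bibitem{SMD} K. C. Sou, A. Megretski, and L. Daniel. A quasi-convex optimization approach to parameterized model order reduction. \emph{IEEE Trans. Computer-Aided Design}, 27, 2008.
\bibitem{ST} S. Srivastava and M. Tulsiani. List decoding expander-based codes up to capacity in near-linear time. \emph{FOCS}, 2025.
\bibitem{Stojnic} M. Stojnic. Various thresholds for $\ell_1$-optimization in compressed sensing. arXiv:0907.3666, 2009.
\bibitem{SPH} M. Stojnic, F. Parvaresh, and B. Hassibi. On the reconstruction of block-sparse signals with an optimal number of measurements. \emph{IEEE Trans. Signal Process.}, 57, 2009.
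\bibitem{TTV} L. Trevisan, M. Tulsiani, and S. Vadhan. Regularity, boosting, and efficiently simulating every high-entropy distribution. \emph{CCC}, 2009.
\bibitem{WB} L. Welch and E. Berlekamp. Error correction for algebraic block codes. U.S. Patent 4,633,470, 1986.
\bibitem{WV} Y. Wu and S. Verd\'u. Optimal phase transitions in compressed sensing. \emph{IEEE Trans. Inform. Theory}, 58, 2012.
\end{thebibliography}
\end{document}
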